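# Singularities from arbitrarily small perturbations of rigid rotation and of stable stratification

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guo–Pausader–Widmayer and Ren–Tian proved that small, sufficiently localized perturbations of a rigidly rotating ideal fluid stay smooth forever. We show that this fails in every Sobolev space, even with any weight $|x|^a$, $a<1$: arbitrarily small smooth compactly supported perturbations can blow up in finite time. In the unweighted case we find the sharp lifespan exponent. We also prove small-data blow-up, with sharp lifespan exponents, for the stably stratified 2D Boussinesq system. Finally, blow-up data for the 3D Euler equations are dense in every $H^m(\mathbb R^3)$, with or without rotation.

## 1. Introduction

We consider the Euler–Coriolis equations on $\mathbb R^3$,
$$\partial_tu+u\cdot\nabla u+Ju+\nabla p=0,\qquad \operatorname{div}u=0,\qquad Ju=\Omega\,e_3\times u. \tag{EC}$$
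By scaling and reflection we may take $\Omega\in\{0,1\}$. For $\Omega=1$ they describe Euler flows near rigid rotation. We also consider perturbations of the stably stratified rest state on $\mathbb R^2$,
$$\partial_tv+v\cdot\nabla v+\nabla p=-\varrho e_2,\qquad \partial_t\varrho+v\cdot\nabla\varrho=v_2,\qquad\operatorname{div}v=0. \tag{B}$$
All initial velocities are divergence free, and $T_*$ denotes the lifespan of the smooth solution.

### Previous results

Let $\mathcal S=x\cdot\nabla$ and $\mathcal R=x_1\partial_2-x_2\partial_1$. For $\Omega=1$, Guo, Pausader and Widmayer [GPW] proved global existence and scattering for small, localized, axisymmetric data. Ren and Tian [RT] removed the symmetry. They assume that many derivatives of $u_0$, many of the fields $\mathcal S^i\mathcal R^ju_0$, and $|x|^{1+\beta_0}u_0$ are small in $L^2$, where $\beta_0>0$ is small. Without localization, Strichartz estimates [KLT] give only long-time existence.

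For (B), data of size $\varepsilon$ satisfy $T_*\gtrsim\varepsilon^{-4/3}$ in Sobolev spaces (Jurja–Ko [JK], after Elgindi–Widmayer [EW]). Localized data satisfy $T_*\gtrsim\varepsilon^{-2}$ (Jurja–Widmayer [JW]). Whether solutions become singular after that time is posed as an open problem in [JW].

Unforced blow-up from smooth data, without boundary, was proved in 2026. For $\Omega=0$ it is due to OpenAI [O] on $\mathbb R^3$ (see also [Z]), to Alpöge–Buckmaster–Coiculescu [ABC] on $\mathbb T^3$, and to Shao–Wei–Zhang [SWZ] for axisymmetric flows. For the Boussinesq equations without background stratification it is due to Chen–Hou–Xiang [CHX] and Shao–Wei–Zhang [SWZ, Theorem 1.4]. These theorems do not concern small perturbations of a dispersively stable state, and rescaling does not produce such perturbations.

### New results

Put $\|u\|_{m,a}=\sum_{|\alpha|+i+j\le m}\|\langle x\rangle^a\partial^\alpha\mathcal S^i\mathcal R^ju\|_{L^2}$.

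**Theorem 1.** *Let $\Omega=1$, $m\in\mathbb N$, $0\le a<1$ and $\delta>0$. For every sufficiently small $\varepsilon>0$ there is $u_0\in C_c^\infty(\mathbb R^3)$ with*
$$\|u_0\|_{m,a}\le\varepsilon,\qquad T_*\le\varepsilon^{-\frac2{1-a}-\delta}.$$

Thus the exponent of the weight in [RT] cannot be lowered below $1$. By scaling, no rotation speed prevents blow-up on a ball of $H^m$. For $a=0$ and $m\ge4$ the lifespan exponent $2$ is sharp (Section 6).

**Theorem 2.** *Let $m\in\mathbb N$ and $\delta>0$. For every sufficiently small $\varepsilon>0$, each of the following holds for some data $f=(v_0,\varrho_0)\in C_c^\infty(\mathbb R^2)$ for* (B).

(a) $\|f\|_{H^m}\le\varepsilon$ *and* $T_*\le\varepsilon^{-4/3-\delta}$.

(b) $\sum_{|\alpha|+j\le m}\|\langle x_1\rangle^m\partial^\alpha(x_2\partial_2)^jf\|_{L^1\cap L^2}\le\varepsilon$ *and* $T_*\le\varepsilon^{-2-\delta}$.

So small-data global regularity fails for (B), and the exponents in [JK] and [JW] are optimal.

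**Theorem 3.** *For every $\Omega\in\mathbb R$ and every $m$, the fields $u_0\in C_c^\infty(\mathbb R^3)$ with $T_*<\infty$ are dense among the divergence-free fields in $H^m(\mathbb R^3)$.*

Our data are not axisymmetric. We do not decide the endpoint $a=1$, and we do not claim that the blow-up is stable.

### Method

We use a cascade in the sense of Córdoba and Martínez-Zoroa [CM], built from localized Craik–Criminale waves [CC]. From [O] we take the plan of passing through a sequence of exact solutions, each obtained from a Gevrey expansion with exponentially small residual.

The constructions [O, ABC, SWZ] control corrections by a two-point boundary value problem in time. In [O, ABC] this requires $T^2$ times an upper bound for the pressure Hessian to be small. That condition fails near rigid rotation on the long time intervals needed here. We solve forward Cauchy problems instead, using three new ingredients.

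1. In a Gevrey class adapted to a shear layer, the instability of the layer costs only a tiny loss of radius (Lemma 2.5). We therefore localize each wave to a thin sheet parallel to the previous one.
2. The waves obey a scalar Sturm–Liouville equation, for which a nearly degenerate inflection, a *fold*, reproduces itself (Section 4). This is related to the idea in [AB, CHX] of starting a wave when the vorticity of its predecessor returns to zero.
3. Two parametric resonances create a fold from a small inertial wave packet (Section 5).

The only PDE results used without proof in Theorems 1–3 are local existence, uniqueness and continuous dependence in $H^s$, $s\ge3$.

## 2. Lagrangian estimates

The letters $C,c$ denote large and small absolute constants, and $K$ always denotes a large number with $K\ge T$. A dot means $\partial_t$, and $e=e_2$.

Sections 2–5 also apply in the *planar case*. There all fields are independent of $x_2$, cutoffs in $x_2$ are omitted, and norms and supports refer to $(x_1,x_3)$. Planar solutions of (EC) with $\Omega=1$ are exactly the solutions $v=(u_3,u_1)$, $\varrho=-u_2$ of (B) in the variables $(x_3,x_1)$.

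### 2.1 The equation

A *flow* is a map $X=\mathrm{id}+\eta$ with $\eta\in C^3([0,T];H^\infty)$ and $\eta(0)=0$. Let $F=\nabla X$, let $F^\sharp$ be its adjugate, let $P$ be the Leray projector, and let $Q=I-P$. Define
$$\mathcal E(X)=P\big[F^T\dot X+J\eta+\tfrac12(\nabla\eta)^TJ\eta\big]+Q\big[F^\sharp\dot X\big].$$
Modulo gradients, the time derivative of the first bracket is $F^T(\ddot X+J\dot X)$. Piola's identity gives
$$\operatorname{div}\mathcal E(X)=\partial_t\det F.\tag{2.1}$$
Hence $\mathcal E(X)=u_0$ exactly when $X$ is the flow map of the solution of (EC) with data $u_0$. We then call $X$ a *solution*.

Discarding gradients under $P$, and using (2.1) under $Q$, gives
$$\begin{gathered}\mathcal E(X+\zeta)-\mathcal E(X)=P\mathcal M+Q\partial_t\mathcal V,\\ \mathcal M=F^T\dot\zeta+(F^TJ-\dot F^T)\zeta+(\nabla\zeta)^T(\dot\zeta+\tfrac12J\zeta),\qquad \mathcal V=\int_0^1(F+s\nabla\zeta)^\sharp\zeta\,ds.\end{gathered}\tag{2.2}$$
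In particular the linearization has order zero in $x$:
$$L_X\zeta=P\big[F^T\dot\zeta+(F^TJ-\dot F^T)\zeta\big]+Q\partial_t(F^\sharp\zeta).$$
We always invert it with $\zeta(0)=0$. With $A=\dot FF^{-1}$ and the operator norm on matrices, put
$$s_X(t)=\|A^{\rm sym}\|_{L^\infty}+\tfrac12\|\operatorname{tr}A\|_{L^\infty},\qquad\mathcal I(X)=\int_0^Ts_X\,dt .$$

### 2.2 Norms

A *frame* is a triple $D_i=\ell_i\partial_{n_i}$, where $(n_i)$ is an orthonormal basis containing $e$. The numbers $\ell_i>0$ are its *lengths*. For a weight $w(t)>0$ and $0<\rho\le1$, set
$$\|f\|_{\rho,w}=\sum_\alpha\frac{\rho^{|\alpha|}}{\alpha!^2}\sum_{i\le3}\sup_t\frac{\|\partial_t^iD^\alpha f(t)\|_{L^2}}{w(t)} .$$
We omit $w$ when $w=1$. We write $|f|_\rho$ for the analogous $L^\infty$ norm, and $|f|_0$ for its term $\alpha=0$. For quantities that already contain a time derivative, such as $\mathcal E$, $L_X\zeta$ and $\mathcal M$, the inner sum runs over $i\le2$.

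The following facts are elementary. Let $\rho'=(1-\sigma)\rho$ with $0<\sigma\le\frac12$.

* **(N1)** $\|fg\|_{\rho,w}\le C|f|_\rho\|g\|_{\rho,w}$, and weights multiply in products. The operators $P$ and $Q$ are bounded for $\|\cdot\|_{\rho,w}$.
* **(N2)** $\|D_if\|_{\rho'}\le C\sigma^{-2}\rho^{-1}\|f\|_\rho$, and likewise for $|\cdot|$. By Sobolev's inequality, $|f|_{\rho'}\le C(\sigma\rho)^{-C}(\prod\ell_i)^{-1/2}\|f\|_\rho$.
* **(N3)** $\|D_if\|_{\rho',w}\le C\sigma^{-4}\rho^{-1}\big(\|f\|_{\rho',w}+e^{-1/\sigma}\|f\|_{\rho,w}\big)$.
* **(N4)** Suppose the vectors of a second frame are combinations of the $D_i$ with coefficients at most $b\rho$, where $b\le c$. Then the norm $|f|_1$ in the second frame is at most $|f|_0+Cb|f|_\rho$. The same holds in $L^2$.

For (N2) and (N3), note that $D^\alpha f$ enters $\|D_if\|_{\rho'}$ with coefficient $\alpha_i^2\rho'^{|\alpha|-1}/\alpha!^2$. For (N3), split the sum at $|\alpha|=\sigma^{-2}$.

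### 2.3 Linear estimates and exact correction

**Lemma 2.1.** *Let $X$ be a flow with $|F|_1\le K$ and $\det F\ge\frac12$. Then $\mathcal I(X)\le K^C$. If $\dot w\ge s_Xw$ and $\rho\le K^{-C}$, then $\|L_X^{-1}f\|_{\rho,w}\le K^C\|f\|_{\rho,w}$.*

*Proof.* The first claim is clear. The coefficient of $\dot\zeta$ in $L_X$ is $\mathsf E=PF^T+QF^\sharp$. Since $\langle a,b\rangle=\langle Pa,b\rangle+\langle a,Qb\rangle$,
$$\int\det F\,|z|^2=\langle F^Tz,F^\sharp z\rangle=\langle P\mathsf Ez,F^\sharp z\rangle+\langle F^Tz,Q\mathsf Ez\rangle .$$
So $\|z\|_{L^2}\le K^C\|\mathsf Ez\|_{L^2}$. As $\mathsf E(0)=I$, continuity in $t$ shows that $\mathsf E$ is invertible on $L^2$. Commuting with derivatives, it is invertible on each $H^s$. Thus $L_X\zeta=f$ is a linear ODE in these spaces.

Note that $QF^\sharp\zeta=r:=\int_0^tQf$. Apply the same splitting to $\langle F^T\dot\zeta+(F^TJ-\dot F^T)\zeta,F^\sharp\zeta\rangle$. For $\mathsf e=\|(\det F)^{1/2}\zeta\|_{L^2}$ this gives
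$$\mathsf e\dot{\mathsf e}\le s_X\mathsf e^2+K^C\big(\|f\|_{L^2}\mathsf e+(\|f\|_{L^2}+\mathsf e)\|r\|_{L^2}\big).$$
Therefore $\sup\|\zeta\|_{L^2}/w\le K^C\sup\|f\|_{L^2}/w$. Time derivatives are bounded by differentiating the equation.

Finally apply $D^\alpha$, use Leibniz's rule, and sum over $|\alpha|\le n$. The partial sums $\Sigma_n$ of $\|\zeta\|_{\rho,w}$ satisfy $\Sigma_n\le K^C\|f\|_{\rho,w}+\rho K^C\Sigma_n$, and the last term is absorbed. We call this step the *commutator argument*. ∎

**Lemma 2.2 (null structure).** *Let $X,X^-$ be flows and $Z=X-X^-$. Let $\nabla_\parallel$ be the gradient along a fixed plane. For $\lambda>0$ put $\|f\|^*=\lambda\|f\|_{\rho,w}+\|\nabla f\|_{\rho,w}$. Then $f=(L_X-L_{X^-})\zeta$ satisfies*
$$\|f\|^*+\Big\|\int_0^tQf\Big\|^*\le C(|F|_\rho+|F^-|_\rho)\Big[(\lambda|Z|_\rho+|\nabla_\parallel Z|_\rho)\|\nabla\zeta\|_{\rho,w}+|\nabla Z|_\rho\|\nabla_\parallel\zeta\|_{\rho,w}\Big].$$

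*Proof.* The field $Pf$ is the projection of a sum of one-forms $\zeta^a\,dZ^b$, with at most one time derivative on a factor. Such a form equals $-Z^b\,d\zeta^a$ modulo exact forms, and its exterior derivative is $d\zeta^a\wedge dZ^b$.

Next, $\int_0^tQf=Q(F^\sharp-(F^-)^\sharp)\zeta$. Its divergence is a sum of terms
$$d\zeta^a\wedge dZ^b\wedge dY^c=\pm\, d(Z^b\,d\zeta^a\wedge dY^c),\qquad Y\in\{X,X^-\}.$$
The expressions with $Z$ undifferentiated bound the $L^2$ norms. Gradients are bounded by curl and divergence, and
$$|d\zeta^a\wedge dZ^b|\le C(|\nabla_\parallel Z||\nabla\zeta|+|\nabla Z||\nabla_\parallel\zeta|).$$
Leibniz's rule completes the proof. ∎

**Lemma 2.3 (exact correction).** *In Lemma 2.1 let the lengths lie in $[M^{-1},M]$, with $M\ge K$. Put $B=Me^{\mathcal I(X)}$ and $r=\|\mathcal E(X)-u_0\|_1$. If $r\le B^{-C}$, the solution $X+\zeta$ with data $u_0$ exists on $[0,T]$. For $\rho=K^{-C}$ it satisfies $\|\zeta\|_\rho+|\zeta|_\rho+|\nabla\zeta|_\rho\le B^Cr$.*

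*Proof.* Use the algebra norm $\sum_{|\beta|\le3}\|\partial^\beta\zeta\|_\rho$. Commuting three more derivatives in Lemma 2.1 bounds $L_X^{-1}$ by $B^C$ in this norm.

The remainder $\mathcal N(\zeta)=\mathcal E(X+\zeta)-\mathcal E(X)-L_X\zeta$ is quadratic plus cubic. By (2.1) and (2.2), its divergence and curl involve only first space derivatives of $\zeta$ and $\dot\zeta$. So these multilinear maps have norm at most $M^C$. Hence $\zeta\mapsto L_X^{-1}(u_0-\mathcal E(X)-\mathcal N(\zeta))$ is a contraction on a ball of radius $B^Cr$. ∎

The next lemma is a form of Neishtadt's iteration [N].

**Lemma 2.4.** *Suppose $\|\Phi(0)\|_{\rho_0}\le r/2$, and*
$$\|\Phi(U)-\Phi(U')\|_{(1-\sigma)\rho}\le\tfrac12\|U-U'\|_\rho$$
*whenever $\rho_0/2\le\rho\le\rho_0$ and $\|U\|_\rho,\|U'\|_\rho\le r$. Then some $U$ satisfies $\|U\|_{\rho_0/2}\le r$ and $\|\Phi(U)-U\|_{\rho_0/2}\le2^{-1/(2\sigma)}r$.*

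*Proof.* By induction, $U_n=\Phi^n(0)$ satisfies $\|U_{n+1}-U_n\|_{(1-\sigma)^n\rho_0}\le2^{-n-1}r$. Stop at $n=\lfloor1/(2\sigma)\rfloor$. ∎

### 2.4 Layers

A pair of solutions $(X^-,X)$ is a **$(K,k)$-layer** if, for some unit vector $\tau\perp e$ and some $\ell\in[k^{-1/100},1]$, in the frame $\ell(\partial_e,\partial_\tau,k^{-1}\partial_{e\times\tau})$ we have
$$|F|_1+|F^-|_1+k^{-1/2}|\nabla F^-|_1+k^{3/4}|X-X^-|_1\le K.\tag{2.3}$$
The next estimate is the key one. It involves $\mathcal I(X^-)$, which will be much smaller than $\mathcal I(X)$.

**Lemma 2.5.** *Let $(X^-,X)$ be a $(K,k)$-layer with $k\ge K^C$, and let $\sigma=k^{-1/100}\le\rho\le K^{-C}$. Then*
$$\|L_X^{-1}f\|_{(1-\sigma)\rho}\le k^3e^{\mathcal I(X^-)}\|f\|_\rho .$$

*Proof.* Let $\zeta=L_X^{-1}f$. Lemma 2.1 gives the crude bound $\|\zeta\|_\rho\le e^{K^C}\|f\|_\rho$.

Use $\|\cdot\|^*$ at radius $\rho'=(1-\sigma)\rho$, with $\lambda=k^{1/2}$, $w=\exp\int_0^ts_{X^-}$ and $\nabla_\parallel=(\partial_e,\partial_\tau)$. Then $\|\zeta\|^*<\infty$ by (N2). Since $|\nabla F^-|_1\le K\lambda$, commuting one derivative in Lemma 2.1 bounds $L_{X^-}^{-1}$ by $K^C$ in this norm.

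Write $L_{X^-}\zeta=f-(L_X-L_{X^-})\zeta$. Lemma 2.2 and (2.3) give
$$\|\zeta\|^*\le K^C\big(\|f\|^*+k^{-1/4}\|\zeta\|^*+\|\nabla_\parallel\zeta\|_{\rho',w}\big).$$
By (N3) and the crude bound,
$$\|\nabla_\parallel\zeta\|_{\rho',w}\le Ck^{6/100}\big(k^{-1/2}\|\zeta\|^*+e^{K^C-k^{1/100}}\|f\|_\rho\big).$$
Both terms containing $\|\zeta\|^*$ are absorbed. Finally $\|f\|^*\le k^2\|f\|_\rho$ and $w\le e^{\mathcal I(X^-)}$. ∎

## 3. Adding a wave

### 3.1 The amplitude equation

Let $X$ be a solution with $|F|_1\le K$. Put $G=F^TF$ and $W=F^T\dot F-\dot F^TF+F^TJF$. Taking the curl of $\mathcal E(X)=u_0$ gives $W=\nabla u_0-(\nabla u_0)^T+J$, which is independent of $t$.

For $0\ne\tau\perp e$, let $\xi=e\times\tau$ and let $\Pi$ be the orthogonal projection onto $\xi^\perp$. The amplitude equation is
$$\Pi(G\dot v+Wv)=0,\qquad v\perp\xi.\tag{3.1}$$
It is a trace-free $2\times2$ system.

At $x=0$ we reduce it to a scalar equation. Let $E=Fe$, let $\pi$ be the orthogonal projection onto $E^\perp$, and set
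$$\Gamma=\pi F|_{e^\perp},\qquad\mathbf a=\frac{\pi(2\dot E+JE)}{|E|^2},\qquad\varpi=\varpi(\tau)=e\cdot W\tau,\qquad b=\frac{E\cdot F\tau}{|E|^2}.$$
The map $\Gamma:e^\perp\to E^\perp$ and its inverse are bounded by $K^C$. For $v=y\tau+\mathsf xe$, the two components of (3.1) are equivalent to
$$\dot{\mathsf x}+b\dot y=-\varpi y/|E|^2,\qquad |\Gamma\tau|^2\dot y=\varpi(\mathsf x+by)=:q.$$
Direct differentiation gives $\dot b-\varpi/|E|^2=\mathbf a\cdot\Gamma\tau$. So for $\varpi\ne0$, (3.1) is equivalent to
$$\Delta\dot y=q,\qquad\dot q=Vy,\qquad\text{where }\Delta=|\Gamma\tau|^2,\quad V=\varpi(\tau)\,\mathbf a\cdot\Gamma\tau .\tag{3.2}$$
Rescaling $\tau$ multiplies $\Delta,V,q$ by one constant.

Let $|\tau|=1$. Suppose $F$ is replaced by $F(I+hv\otimes\xi)$ and $W$ is kept. Then $E,\mathbf a,\varpi(\cdot)$ are unchanged. For $\tau_+=\xi+B\tau$ the new coefficients are
$$\Delta_+=|\Gamma\xi+\psi\Gamma\tau|^2,\qquad V_+=\big(\varpi(\xi)+B\varpi(\tau)\big)\,\mathbf a\cdot(\Gamma\xi+\psi\Gamma\tau),\qquad\psi=B+hy.\tag{3.3}$$

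A **$K$-wave** on $X$ consists of a unit vector $\tau\perp e$ with $|\varpi|\ge1/K$, a solution $z=(y,q)$ of (3.2), a time $t_w$, and a positive nondecreasing function $g$ with $g(T)=1$. We require that the propagator $U$ of (3.2) and the solution $z$ satisfy
$$|U(t,s)|\le K\frac{g(t)}{g(s)}\quad(s\le t),\qquad|z(t_w)|\le Kg(t_w).$$
The *gain* of the wave is $\mathcal G=-\log g(t_w)$. Its *loss* is $\mathcal L=\log(g(t_w)/g(0))$. Since $\det U=1$, we have $|U(s,t)|=|U(t,s)|$. Thus $|z|\le K^2$ on $[0,T]$ if $\mathcal G\ge\mathcal L$.

**Lemma 3.1.** *Let $|\varpi|\ge1/K$. Suppose that $0<|z(s)|\le K|z(t)|\le K^2$ for $t_w\le s\le t\le T$. Suppose also that $|U(t,s)|\le Ke^{\lambda(t)-\lambda(s)}$ for $s\le t\le t_w$, with $\lambda$ nondecreasing. Then $z$ defines a $K^C$-wave with loss $\lambda(t_w)-\lambda(0)$ and gain at least $\log(|z(T)|/|z(t_w)|)$.*

*Proof.* In the moving basis $(z,z^\perp)/|z|$ the system is triangular. Its diagonal is $\pm\partial_t\log|z|$, and its off-diagonal entry is $O(K^C)$. Solving it gives $|U(t,s)|\le K^C|z(t)|/|z(s)|$ for $t_w\le s\le t$. Take $g(t)=\max_{[t_w,t]}|z|/\max_{[t_w,T]}|z|$ for $t\ge t_w$, and $g(t)=g(t_w)e^{\lambda(t)-\lambda(t_w)}$ for $t\le t_w$. ∎

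### 3.2 From a wave to an exact solution

Fix $C_0$ larger than the constants in Lemmas 2.1 and 2.5.

**Proposition 3.2.** *There is an absolute constant $C_1$ with the following property. Let $X$ be a solution with data $u_0$ carrying a $K$-wave, with $|F|_1\le K$ in a frame with lengths in $[M^{-1},1]$. Suppose*
$$K\le H,\quad M^{-1}\le\sigma\le H^{-C_1},\quad k:=M^{C_1}\le e^K,\quad\mathcal L\le\log M,\quad\mathcal G\ge4\log k .$$
*Suppose also that for some weight $w$ with $g^2\le w\le1$,*
$$\|L_X^{-1}f\|_{(1-\sigma)\rho,w}\le M\|f\|_{\rho,w}\qquad(\sigma\le\rho\le K^{-C_0}).\tag{3.4}$$
*Then there is a divergence-free $u_1\in C_c^\infty(\{|x|<1\})$ such that for all $|h|\le H$:*

1. $\|hu_1\|_{C^n}\le n!^2k^{2n+2}e^{-\mathcal G}$ *for all $n$.*
2. *The solution $X_+$ with data $u_0+hu_1$ exists on $[0,T]$, and $(X,X_+)$ is an $(H^C,k)$-layer with $\ell=k^{-1/200}$.*
3. *At $x=0$, $F_+=F(I+hv\otimes\xi)+O(k^{-1/2})$ in $C^3[0,T]$, and $W_+=W+O(k^{-1/2})$.*

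*In particular* (3.3) *holds for $X_+$ with error $O(k^{-1/4})$ in $C^2$ when $|B|\le H^2$.*

*Proof.* The constants $C$ below do not depend on $C_1$.

**Step 1: the leading amplitude.** On the box $\mathcal B=\{|x\cdot n_i|\le r_0\ell_i\}$, the coefficients of (3.1) differ from their values at $0$ by $O(K^Cr_0)$. For $r_0=K^{-C}$, Gronwall's inequality bounds the propagator of (3.1) and its inverse by $K^Cg(t)/g(s)$ throughout $\mathcal B$.

By the commutator argument, $\Pi(G\partial_t+W)$ with zero initial data has an inverse of norm at most $K^C$ for $\|\cdot\|_{\rho,g}$, on fields supported in $\mathcal B$. This holds for $\rho\le\rho_0=K^{-C}$, and we take $\rho_0\le K^{-C_0}$.

Let $\chi$ be a Gevrey cutoff adapted to $\mathcal B$ with $\chi(0)=1$. Let $\mathbf v(t,x)$ solve (3.1) with $\mathbf v(t_w,x)=h\chi(x)v(t_w)$. Apply the same argument forward and backward from $t_w$. After decreasing $\rho_0$ by a power of $K$,
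$$|\mathbf v|_{\rho_0}\le K^CH,\qquad|\mathbf v(0,\cdot)|_{\rho_0}\le M^Cg(t_w),\qquad g(t_w)\le\min(Mg(0),k^{-4}).$$
Put $\mathbf c=-\Pi W\mathbf v(0,\cdot)$, so that $\Pi(G\partial_t+W)(\mathbf v-\mathbf v(0))=\mathbf c$. With $\theta=k\xi\cdot x$ and $\mathbf c_1=\operatorname{curl}(\xi\times\mathbf c)$, define
$$hu_1=\operatorname{curl}(k^{-2}\xi\times\mathbf c\cos\theta)=k^{-1}(\mathbf c\sin\theta+k^{-1}\mathbf c_1\cos\theta).$$
This gives assertion 1 and the claim about $W_+$.

**Step 2: the two-scale system.** We seek $\zeta=k^{-1}Z(t,x,k\xi\cdot x)$, with $Z$ periodic in $\theta$ and $Z(0)=0$. Adjoin $\partial_\theta$ to the frame. A bar denotes the mean in $\theta$, and a tilde the remainder.

Since $\nabla\zeta=Z_\theta\otimes\xi+k^{-1}\nabla_xZ$, in (2.2) we can write $k\mathcal M=\mathcal M_0+k^{-1}\mathcal M_1$ and $k\mathcal V=\mathcal V_0+k^{-1}\mathcal V_1$. The subscript $0$ means that $\nabla\zeta$ is replaced by $Z_\theta\otimes\xi$.

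Introduce a scalar $\phi$ of mean zero, measured with two time derivatives. Put $R=\tilde{\mathcal M}_1-\mathbf c_1\cos\theta-\nabla_x\phi$. The equation $\mathcal E(X+\zeta)=u_0+hu_1$ follows from
$$\begin{aligned}
\text{(a)}\quad&\Pi\tilde{\mathcal M}_0=\mathbf c\sin\theta-k^{-1}\Pi R,\qquad\xi\cdot\tilde{\mathcal V}_0=-k^{-1}\big(\xi\cdot\tilde{\mathcal V}_1+\partial_\theta^{-1}\operatorname{div}_x(\tilde{\mathcal V}_0+k^{-1}\tilde{\mathcal V}_1)\big),\\
\text{(b)}\quad&P\bar{\mathcal M}_0+Q\partial_t\bar{\mathcal V}_0=-k^{-1}(P\bar{\mathcal M}_1+Q\partial_t\bar{\mathcal V}_1),\\
\text{(c)}\quad&\phi_\theta=\xi\cdot\tilde{\mathcal M}_0+k^{-1}\xi\cdot R .
\end{aligned}$$
Indeed, (a) and (c) say that at $\theta=k\xi\cdot x$ the field $\tilde{\mathcal M}-hu_1$ is a gradient and $\tilde{\mathcal V}$ is divergence free.

If the terms carrying $k^{-1}$ are given, this system is triangular. The quadratic part of $\mathcal M_0$ is parallel to $\xi$. Moreover $(F+a\otimes\xi)^\sharp$ is affine in $a$, and $\xi^T(F+a\otimes\xi)^\sharp=\xi^TF^\sharp$. So the left sides of (a) are
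$$\Pi(G\partial_t+W)F^{-1}\tilde Z\qquad\text{and}\qquad\xi\cdot F^{-1}\tilde Z,$$
and Step 1 determines $\tilde Z$. The left side of (b) is $L_X\bar Z$ plus a quadratic expression in $\tilde Z$, so (b) determines $\bar Z$. Then (c) determines $\phi$.

**Step 3: iteration.** Let $\Phi(\tilde Z,\bar Z,\phi)$ be the solution of the triangular system when the terms carrying $k^{-1}$ are evaluated at $(\tilde Z,\bar Z,\phi)$. Take $\tilde Z,\phi$ supported in $\mathcal B$ and measured with weight $g$. Measure $\bar Z$ with weight $w$.

Each oscillatory source contains an oscillatory factor, so it has weight $g$ and support in $\mathcal B$. Each mean source contains $\bar Z$ or two oscillatory factors, so it has weight $w$.

By (N1), (N2) and (3.4), each of the finitely many operations in $\Phi$ costs a factor $M^C$ in norm and a factor $1-\sigma$ in radius. Thus $\|\Phi(0)\|_{\rho_0/2}\le M^C$. On the ball of twice this size, $\Phi$ has Lipschitz constant at most $M^C/k\le\frac12$, with a loss of a factor $1-C\sigma$ in radius.

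Lemma 2.4 gives a solution of (a)–(c) at radius $\rho_0/8$, up to errors $M^Ce^{-c/\sigma}$. Its norm is at most $M^C$, and
$$\tilde Z=F\mathbf v\sin\theta+O(M^C/k).$$

**Step 4: the exact solution.** Set $\theta=k\xi\cdot x$ and use the frame $k^{-1/400}(\partial_e,\partial_\tau,k^{-1}\partial_\xi)$. On profiles, its vectors act as combinations of the $D_i$ and $\partial_\theta$ with coefficients $O(Mk^{-1/400})$. By (N4), in the new frame,
$$|F|_1+|F+\nabla\zeta|_1\le H^C,\qquad|\zeta|_1\le M^C/k,\qquad|\nabla F|_1\le M^C,$$
$$\|\mathcal E(X+\zeta)-u_0-hu_1\|_1\le k^Ce^{-c/\sigma}.$$
For $Q\tilde{\mathcal V}$ we used $\|Qf\|_{L^2}\le C\|\operatorname{div}f\|_{L^2}$. This follows from Poincaré's inequality for $f$ supported in the unit ball.

By (2.1), $\det(F+\nabla\zeta)\ge\frac12$. Also $1/\sigma\ge H^{C_1}$, whereas $\log k+\mathcal I(X+\zeta)\le H^C$. So Lemma 2.3 gives the exact solution, with a correction of size $O(k^{-1})$ at radius $H^{-C}\ge k^{-1/400}$. Assertions 2 and 3 follow. ∎

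## 4. The cascade

A $K$-wave has a **fold of width $d$** at $t_*\in[1/K,T-1/K]$ if
$$V(t_*)=0,\qquad|\dot V(t_*)|\ge1/K,\qquad y(t_*)=1,\qquad q(t_*)=-\dot V(t_*)d^2/18,\tag{4.1}$$
$$|y-1|+|q|+|V|\ge(t_*-t)/K\qquad(0\le t\le t_*).\tag{4.2}$$

Fix an absolute constant $N$, much larger than $C_1$ and all the constants $C$ of this section. A **seed** with parameters $(K,M)$ is a pair $(X^-,X)$ with these properties.

* **(S1)** It is a $(K,k)$-layer with $k\ge K^{N^2}$, and $X$ satisfies $|\mathbf a|\ge1/K$ on $[0,T]$.
* **(S2)** $X$ carries a $K$-wave with a fold of width $d\in[K^{-3N},K^{-N}]$.
* **(S3)** $\max(k^3e^{\mathcal I(X^-)},e^{\mathcal L},K^{N^5})\le M\le e^{K/C_1}$ and $\mathcal G\ge4C_1\log M$.

**Proposition 4.1.** *Every seed with $K$ sufficiently large yields a seed $(X,X_+)$ on a subinterval $[0,T_+]$, with parameters $K_+=d^{-C}$ and $M_+=\exp(d^{-1/10})$. The data change by a field supported in the unit ball, of $C^n$ norm at most $n!^2M^{C_1(2n+2)}e^{-\mathcal G}$. Moreover*
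$$\mathcal G_+\ge K\log M_+,\qquad\max_t|F_+(t,0)|\ge1/d,\qquad d_+=K_+^{-3N},\qquad\ell_+=k_+^{-1/200}.$$
*The new pair is also a seed with parameters $(K_+^2,M_+^2)$.*

*Proof.* By Lemma 2.5, Proposition 3.2 applies with $H=d^{-5}$, $\sigma=k^{-1/100}$, $w=1$ and new frequency $k_+=M^{C_1}$. It remains to choose $h$ and a wave on $X_+$. The error $k_+^{-1/4}\le d^{100}$ in (3.3) is absorbed in every estimate below. Note that $K^C\le d^{-1/100}$.

**Step 1: rescaling.** Put $\varkappa=\dot V(t_*)/(2\Delta(t_*))$, $t_1=t_*-d/3$, $t=t_1+ds$ and $p(s)=s^2(1-s)$. Taylor's formula and (4.1) give
$$\begin{aligned}\dot y&=\varkappa\big((t-t_*)^2-d^2/9\big)+O\big(K^C(d+|t-t_*|)^3\big),\\ y-y(t_1)&=-\tfrac13\varkappa d^3p(s)+O\big(K^C(d+|t-t_*|)^4\big).\end{aligned}\tag{4.3}$$
At $t_*$ we have $\mathbf a\cdot\Gamma\tau=0$, hence $|\mathbf a\cdot\Gamma\xi|\ge K^{-C}$. Let $\mu$ range over an absolute interval $[\mu_0,\mu_1]\subset(0,\infty)$, fixed in Step 2. Take
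$$h=-\frac{9\,\varpi\,\mathbf a\cdot\Gamma\xi}{\mu\,\Delta\,\varkappa^2d^4}\bigg|_{t=t_*},\qquad B=-hy(t_1),\qquad\psi_0=-\tfrac13h\varkappa d^3 .$$
Then $|h|d^4$ and $|\psi_0|d$ lie in $[K^{-C},K^C]$. In $C^1(|s|\le1)$,
$$\psi=\psi_0\big(p+O(K^Cd)\big),\qquad V=-\tfrac13\varkappa\Delta(t_*)d\,\big(p''+O(K^Cd)\big).$$
Divide (3.3) by $\Delta(t_*)\psi_0^2$. In the variable $s$, the new wave equation becomes $\mathsf Py_+'=\mathsf q$, $\mathsf q'=\mathsf Vy_+$, with
$$\mathsf P=p^2+O(K^Cd),\quad\mathsf V=\mu-pp''+O(K^Cd)\quad\text{in }C^1,\qquad0<\mathsf P\le C(s^4+K^Cd^2).\tag{4.4}$$

**Step 2: the model $(p^2y')'=(\mu-pp'')y$.** The function $pp''=s^2(1-s)(2-6s)$ is positive on $(0,\frac13)$ and negative on $(\frac13,\frac12]$. On $(0,\frac13)$ it has a single critical point, where it attains its maximum $\bar\mu$. For $0<\mu<\bar\mu$, the potential has two simple zeros $s_-<s_+$ in $(0,\frac13)$.

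The function $Y=py$ solves $Y''=\mu Y/p^2$. Take nonzero data with $y,y'\ge0$ at some $s_0\in(0,\frac1{20})$. Then $Y,Y'>0$ on $(s_0,\frac12]$. The Riccati equation for $Y'/Y$ gives
$$\frac{y'}y=\frac{Y'}Y-\frac{p'}p\le\frac1{s-1/20}+\mu\int_{1/20}^s\frac{ds'}{p^2}-\frac{p'}p\qquad(s>\tfrac1{20}).$$
As $\mu\to0$ we have $s_+\to\frac13$, and the right side at $s_+$ tends to $\frac{60}{17}-\frac92<0$. Fix $\mu_0$ so small that it is negative. Then fix $s_0$ with $pp''\le\mu_0/2$ on $[-s_0,s_0]$.

For $\mu=\bar\mu$ the potential is nonnegative, so $y'>0$ at its double zero. By compactness of the set of normalized data, there is $\mu_1\in(\mu_0,\bar\mu)$ for which $y'(s_+)>0$ for all such data.

**Step 3: amplification and a new fold.** Let $t_w^+$ and $T_+$ correspond to $s=-s_0$ and $s=\frac12$. Start with $(y_+,\mathsf q)=(1,0)$ at $s=-s_0$.

Both components increase on $[-s_0,s_0]$, since $\mathsf V\ge c$ there. On $|s|\le d^{0.45}$ we have $1/\mathsf P\ge cd^{-1.8}$. So $y_++d^{-0.9}\mathsf q$ grows there at rate at least $cd^{-0.9}$. On $[s_0,\frac12]$, (4.4) is a regular perturbation of the model.

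Consequently the size of the solution never drops by more than a constant factor, and its total amplification is at least $\exp(cd^{-0.45})$. Also $y_+>0$ throughout.

Let $s_*$ be the second zero of $\mathsf V$. By Step 2, $(\mathsf q/y_+)(s_*)$ is at most $-c$ for $\mu=\mu_0$ and at least $c$ for $\mu=\mu_1$. It is continuous in $\mu$, because the exact solution $X_+$ depends continuously on $h$. So for any prescribed $0<d_+\le d^2$, some $\mu$ gives
$$(\mathsf q/y_+)(s_*)=-\mathsf V'(s_*)(d_+/d)^2/18 .$$
Fix this $\mu$ and normalize $y_+(s_*)=1$. After normalizing $\tau_+$, (4.1) holds with width $d_+$ and constant $d^{-C}$.

**Step 4: the earlier history.** We bound the new propagator for $t\le t_w^+$.

First let $s_0d\le r:=t_1-t\le r_1$, with $r_1=K^{-C}$ small. By (4.3), $|\psi|/(|h|r^3)\in[K^{-C},K^C]$. Also $|V|\le K^Cr$. Hence
$$\Delta_+\ge K^{-C}h^2r^6,\qquad|V_+|\le K^Ch^2r^4.$$
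For every solution, the norm $|y_+|+|q_+|/(h^2r^5)$ therefore has logarithmic derivative $O(K^C/r)$.

Now let $t\le t_1-r_1$, and put $n=(1+\psi^2)^{1/2}$. Then $\Delta_+\ge K^{-C}n^2$ and $|V_+|\le K^C|h|n$. The norm $|y_+|+|q_+|/(|h|n^3)^{1/2}$ has logarithmic derivative at most
$$K^C(|h|/n)^{1/2}+\tfrac32|\dot n|/n.\tag{4.5}$$
By (4.2) and (3.2), the function $f=y-y(t_1)$ satisfies $|f|+|\dot f|+|\ddot f|\ge K^{-C}$ here. Also $\|f\|_{C^3}\le K^C$. Divide the range into at most $K^C$ intervals, on each of which one of $|f|,|\dot f|,|\ddot f|$ is at least $K^{-C}$.

In the first case (4.5) is $O(K^C)$. In the other two cases $f$ has at most two monotone pieces on the interval, and $\{|f|\le\lambda\}$ has measure at most $K^C\lambda^{1/2}$. So (4.5) has integral at most $K^C\log|h|$.

Lemma 3.1 now gives a $d^{-C}$-wave with
$$\mathcal L_+\le K^C\log(1/d),\qquad\mathcal G_+\ge d^{-2/5}.$$

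**Step 5: the remaining conditions.** The last two bounds give $|y_+|\le\frac12$ for $t\le t_w^+$. Near the first zero of $\mathsf V$ we have $\mathsf q\ge c$, by integrating $\mathsf q'=\mathsf Vy_+$ back from $s_*$. On the rest of $[-s_0,s_*]$ we have $|\mathsf V|\ge c(s_*-s)$. This proves (4.2) with constant $d^{-C}$.

None of these constants depends on $d_+$. Fix $K_+=d^{-C}$ and then $d_+=K_+^{-3N}$. Conditions (S1) and (S3), for both sets of parameters, follow from Proposition 3.2 and
$$k_+\ge K^{N^5}\ge K_+^{2N^2},\qquad3\log k_++\mathcal I(X)+\mathcal L_++N^5\log K_+\le d^{-1/10}.$$
Finally, $|F_+(t_*,0)|\ge K^{-C}|h|-K^C\ge1/d$. ∎

**Corollary 4.2.** *Let a seed on $[0,T]$ have data $u_0$, with $K$ large depending on $n$. Then there are smooth data $u_\infty$ with $T_*\le T$, equal to $u_0$ outside the unit ball, such that*
$$\|u_\infty-u_0\|_{C^n}\le n!^2M^{C_1(2n+2)}e^{-\mathcal G}+e^{-K}.$$

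*Proof.* Iterate Proposition 4.1 to get solutions $X_j$ with $K_{j+1}\ge K_j^2$. For $j\ge1$, the next increment of the data has $C^n$ norm at most $n!^2M_j^{C_1(2n+2)-K_{j-1}}$. So the data converge in every $C^n$, with the stated bound.

If the solution with data $u_\infty$ were smooth on $[0,T]$, continuous dependence would bound $F_j$ uniformly in $j$. This contradicts $\max_t|F_j(t,0)|\to\infty$. ∎

## 5. A seed from small data

In this section $\Omega=1$.

### 5.1 A Hill equation

Consider
$$\big((1+\psi^2)y'\big)'+\delta(\sqrt3+\psi)y=0,\qquad\psi=\delta-\sqrt3-A\cos t,\qquad A=\delta/\cos t_0,\tag{5.1}$$
and put $q=(1+\psi^2)y'$. For $0<t_0<\pi/2$ the potential has simple zeros at $\pm t_0$ modulo $2\pi$.

**Lemma 5.1.** *There are $t_0\in(0,\pi/2)$, $t^\circ\in\{\pm t_0\}$ and a compact interval of $\delta>0$ on which the monodromy of* (5.1) *is hyperbolic and the following holds. The growing Floquet solution has $y(t^\circ)\ne0$ and $q(-t^\circ)\ne0$, and $(q/y)(t^\circ)$ has opposite signs at the two ends of the interval.*

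*Proof.* First let $t_0=0$. Let $y_e,y_o$ be the even and odd fundamental solutions. By symmetry, the off-diagonal entries of the monodromy are
$$m_{21}=2y_e(\pi)q_e(\pi),\qquad m_{12}=2y_o(\pi)q_o(\pi).$$
For small $\delta$, $y_e>0$ on $[0,\pi]$. For the test function $y=\cos(t/2)$,
$$\frac1\pi\int_0^\pi\big((1+\psi^2)y'^2-\delta(\sqrt3+\psi)y^2\big)dt=\frac12-\frac{3\sqrt3}8\delta+\frac{\delta^2}{16}.$$
This is negative at $\delta=2$, so in that case $y_e$ has a zero in $(0,\pi)$.

Let $\delta_0>0$ be the infimum of the $\delta$ for which $y_e$ has such a zero. At $\delta_0$ we have $y_e>0$ on $[0,\pi)$ and $y_e(\pi)=0$. By the definition of $\delta_0$ and analyticity in $\delta$, $m_{21}$ changes sign there.

We claim that $m_{12}(\delta_0)\ne0$. Since $y_o/y_e$ increases, $y_o>0$ on $(0,\pi]$. Suppose $q_o(\pi)=0$. Then $q_o>0>q_e$ on $(0,\pi)$.

The function $f=(\delta(1+\psi^2)(\sqrt3+\psi))^{1/2}$ increases on $[0,\pi]$, because $\partial_\psi f^2=\delta(\sqrt3\psi+1)^2$. The angle defined by $\tan\varphi=fy/q$ satisfies
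$$\varphi'=\frac f{1+\psi^2}+\frac{f'}{2f}\sin2\varphi .$$
For $y_o$ it runs from $0$ to $\pi/2$ with $\sin2\varphi>0$. For $y_e$ it runs from $\pi/2$ to $\pi$ with $\sin2\varphi<0$. So $\int_0^\pi f/(1+\psi^2)$ is both less than and greater than $\pi/2$. This contradiction proves the claim.

Now take $t_0>0$ small and use the monodromy over $[-t_0,2\pi-t_0]$. Its entry $m_{21}$ changes sign at some $\delta_1$ near $\delta_0$, and $m_{12}(\delta_1)\ne0$. At $\delta_1$, the solution with $q(-t_0)=0$ is a Floquet solution with a real multiplier $\lambda$. It has $q(t_0)\ne0$, because $\sqrt3+\psi<0$ on $(-t_0,t_0)$.

Its reflection $y(-t)$ is therefore an independent Floquet solution, with multiplier $1/\lambda$. Since the monodromy is not $\pm I$, we get $|\lambda|\ne1$.

For $\delta$ near $\delta_1$, the first of these Floquet solutions has $(q/y)(-t_0)=m_{21}/(\lambda-m_{22})$, which changes sign. Either it or its reflection is the growing solution. ∎

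### 5.2 The pump

Fix a small $\vartheta>0$ and a large $R$, and let $S\to\infty$. Implied constants in $O(\cdot)$ may depend on $\vartheta$ and $R$. Put
$$T=(R+1)S,\quad\epsilon=\frac{\log^2S}S,\quad\kappa=S^{-1/2+\vartheta},\quad L=\kappa S,\quad L_3=S^{3\vartheta},\quad\xi_0=(\kappa,0,1),\quad\Lambda_0=|\xi_0|^{-1}.$$
Take compactly supported Gevrey-2 functions $\beta,\chi:\mathbb R\to[0,1]$. We require $\chi=1$ near $0$, $\beta=1$ on $[0,R-1/R]$, and $\beta=0$ on $[R,\infty)$. With $\mathbf b=(1,-i,0)$, define
$$\phi=\beta(x_1/L)\chi(x_2/L)\chi(x_3/L_3),\qquad u^0=\epsilon\,\partial_3\operatorname{curl}\operatorname{Re}\big[i\mathbf be^{i\xi_0\cdot x}\phi\big].\tag{5.2}$$
This packet moves with group velocity $\mathbf c_g=\Lambda_0^3(-\kappa,0,\kappa^2)$. It covers the origin until about time $RS$.

**Lemma 5.2.** *The solution $X_0$ with data $u^0$ exists on $[0,T]$. It satisfies $|F_0|_1\le S^2$ in a frame with lengths $S^{-C}$. Uniformly, with three time derivatives,*
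$$F_0=I-\epsilon\operatorname{Re}\Big[\mathbf b\otimes e_3\,e^{i\xi_0\cdot x}\big(e^{-i\Lambda_0t}\phi(x-\mathbf c_gt)-\phi(x)\big)\Big]+O(\epsilon S^{-2\vartheta}).\tag{5.3}$$
*In particular $s_{X_0}\le(\frac12+o(1))\epsilon$.*

*Proof.* **Linear part.** Let $\eta^0=L_{\rm id}^{-1}u^0=\int_0^te^{-sPJ}u^0ds$. On divergence-free fields, $e^{-tPJ}$ has symbol $\sum_\pm e^{\mp it\Lambda}\Pi_\pm$, where $\Lambda=\xi_3/|\xi|$. The projections $\Pi_\pm(\xi)$ are smooth for $\xi\ne0$, and $\Pi_+(e_3)\mathbf b=\mathbf b$.

Write $\xi=\xi_0+(p_1/L,p_2/L,p_3/L_3)$. The Fourier transform of the envelope decays rapidly in $p$. For $|p|\le L_3/2$, Taylor's formula gives
$$t\,|\Lambda(\xi)-\Lambda_0-\mathbf c_g\cdot(\xi-\xi_0)|=O\big(S\langle p\rangle^4(L^{-1}+\kappa L_3^{-1})^2\big)=O(S^{-2\vartheta}\langle p\rangle^4).$$
Fourier inversion yields (5.3) for $I+\nabla\eta^0$.

Use the frame $(\kappa^{-1}\partial_1,\kappa^{-1}\partial_2,\partial_3)$, and divide Lebesgue measure by the product of its lengths. The factor $\partial_3$ in (5.2) cancels the factor $1/\Lambda$ produced by time integration. Hence $\|\eta^0\|_\rho\le\epsilon S^{4\vartheta}$ at a radius independent of $S$.

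**Nonlinear part.** Let $\mathcal N(\eta)=\mathcal E(\mathrm{id}+\eta)-L_{\rm id}\eta$ and $\Phi(U)=-L_{\rm id}^{-1}\mathcal N(\eta^0+U)$. Use $\|\cdot\|^*$ with $\lambda=\kappa^{1/2}$ and $\nabla_\parallel=(\partial_1,\partial_2)$, and take $\sigma=S^{-\vartheta}$. Since $PJP$ is skew-adjoint,
$$\|L_{\rm id}^{-1}f\|^*\le CT\Big(\|f\|^*+\Big\|\int_0^tQf\Big\|^*\Big).$$
Let $\|U\|^*\le\epsilon\kappa^{1/4}$ and $\eta=\eta^0+U$. After a loss of a factor $1-\sigma$ in radius, (N2) gives
$$\lambda|\eta|+|\nabla_\parallel\eta|\le S^{C\vartheta}\epsilon\kappa^{1/4},\qquad|\nabla\eta|\le S^{C\vartheta}\epsilon,\qquad\|\nabla_\parallel\zeta\|\le S^{C\vartheta}\kappa^{1/2}\|\zeta\|^*.$$
The derivative of $\mathcal N$ is $L_{\mathrm{id}+\eta}-L_{\rm id}$, and $\epsilon T=O(\log^2S)$. Lemma 2.2 therefore bounds the Lipschitz constant of $\Phi$ by $S^{C\vartheta}\kappa^{1/4}$. In the same way, $\|\Phi(0)\|^*\le S^{C\vartheta}\epsilon\kappa^{1/2}$.

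For small $\vartheta$, Lemma 2.4 gives a flow satisfying (5.3), with residual at most $S^C\exp(-cS^\vartheta)$. This flow has $\mathcal I=O(\log^2S)$, so Lemma 2.3 applies. ∎

### 5.3 Two resonances

**Proposition 5.3.** *Let $R$ be large depending on $n$, and then let $S$ be large. There is a seed on $[0,T]$ with $K\ge S$, $\mathcal G\ge cS$ and $\log M\le CS/R$. Its data differ from $u^0$ by a field supported in the unit ball, of $C^n$ norm at most $S^{-2}$.*

*Proof.* **First wave.** By (5.3), for unit $\tau$ near $(\frac12,0,\frac{\sqrt3}2)$ the coefficients of (3.2) on $X_0$ are
$$\Delta=\Delta_0\big(1-2\tau_1\tau_3\epsilon\beta\cos\Lambda_0t\big)+O(\epsilon S^{-2\vartheta}),\qquad V=-V_0\Big(1-\frac{\tau_3}{\tau_1}\epsilon\beta\cos\Lambda_0t\Big)+O(\epsilon S^{-2\vartheta}).$$
Here $\beta=\beta(t/S)$. The constants $\Delta_0=1+O(\epsilon)$ and $V_0=\tau_1^2+O(\epsilon)$ depend continuously on $\tau$. Choose $\tau=(\frac12,0,\frac{\sqrt3}2)+O(\kappa^2)$ so that $V_0/\Delta_0=\nu^2$, where $\nu=\Lambda_0/2$.

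The complex variable $Z=y+iq/(\nu\Delta_0)$ satisfies
$$\dot Z=-i\nu Z+\frac{i\sqrt3}8\epsilon\beta\cos(2\nu t)\,(Z+3\bar Z)+O(\epsilon S^{-2\vartheta}|Z|).$$
Pass to $e^{i\nu t}Z$, and remove the oscillating terms by a real-linear change of variable $I+O(\epsilon)$. The new variable satisfies
$$\dot Y=i\gamma\epsilon\beta\bar Y+O(\epsilon S^{-2\vartheta}|Y|),\qquad\gamma=\frac{3\sqrt3}{16}.$$
The coefficient of the error has integral $o(1)$ on $[0,T]$. Put $g_1(t)=\exp(-\gamma\epsilon\int_t^T\beta)$. By Gronwall's inequality the propagator is at most $Cg_1(t)/g_1(s)$, and there is a solution $Y=g_1(e^{i\pi/4}+o(1))$.

This is an $S^2$-wave with $t_w=0$, no loss, and gain at least $\gamma(R-1)\log^2S$. Together with its first derivative,
$$y_1=g_1(t)\big(\cos(\nu t-\pi/4)+o(1)\big).$$

We have $2\gamma>\frac12$, so twice the growth rate exceeds the strain, as in Grenier's instability method [G]. Hence Lemma 2.1 applies with the weight $w_0=e^{2\gamma\epsilon(t-T)}$. Moreover $w_0\le g_1^2\le e^{4\gamma\log^2S}w_0$, and $4\gamma<2$. So (3.4) holds with $w=g_1^2$, $M=e^{2\log^2S}$ and $\sigma=1/M$.

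Apply Proposition 3.2 with $H=K=S^2$ and $h=-A$, for $A,\delta$ as in Lemma 5.1. We obtain a solution $X_1$, continuous in $\delta$, such that $(X_0,X_1)$ is an $(S^C,k_1)$-layer with $k_1=e^{2C_1\log^2S}$. For $R$ large, the change of data is at most $S^{-2}$ in $C^n$.

**Second wave.** On $X_0$ and $X_1$ we have $\mathbf a=-e_1+O(\epsilon)$. Use (3.3) with $B=\delta-\sqrt3$, where $\xi=(\frac{\sqrt3}2,0,-\frac12)+O(\kappa^2)$. Up to $O(\kappa^2)$ in $C^1$,
$$\Delta_+=1+\psi^2,\qquad V_+=-\tfrac14\delta(\sqrt3+\psi),\qquad\psi=B-Ay_1 .$$
Set $t_w=RS$. On $[0,t_w]$ this system differs from a fixed harmonic oscillator by $O(g_1+\kappa^2)$. Its loss is therefore at most
$$C\int_0^{t_w}g_1\,dt+o(S)\le CS/R.$$

On $[t_w,T]$ the pump has left the origin and $g_1=1$. In the time variable $\nu t-\pi/4$, the coefficients are uniformly $o(1)$-close in $C^1$ to those of (5.1).

Start at $t_w$ in the growing Floquet direction. Any sufficiently narrow cone around that direction is preserved, and uniformly expanded, by all matrices close enough to the hyperbolic monodromy. So the solution stays $o(1)$-close to the growing direction, and it grows by a factor at least $1+c$ in each period. After the normalization below, Lemma 3.1 gives a wave with gain at least $cS$.

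Take $K=S^C$. Let $t_*$ be the zero of $V_+$ corresponding to $t^\circ$ in the last period but one. By Lemma 5.1 and the intermediate value theorem in $\delta$, we can arrange (4.1) with $d=K^{-N}$, after normalizing $y(t_*)=1$.

To check (4.2), note that $|y|\le\frac12$ before $t_w$. After $t_w$, only neighborhoods of the zeros of $V_+$ matter:

* Near the zeros corresponding to $-t^\circ$, we have $|q|\ge c|y|$.
* Near the earlier zeros corresponding to $t^\circ$, we have $|y|\le1-c$.
* Near $t_*$, we have $|V_+|\ge c(t_*-t)$.

Finally, $k_1\ge K^{N^2}$ and $\log k_1+\mathcal I(X_0)=O(\log^2S)$. So (S1)–(S3) hold with $\log M=CS/R$ when $R$ is large. ∎

## 6. Proofs of the theorems

### Theorems 1 and 2

Apply Proposition 5.3 and Corollary 4.2 with $n=m$. They give data $u_0\in C_c^\infty$ with $T_*\le(R+1)S$. The difference $u_0-u^0$ is supported in the unit ball and has $C^m$ norm at most $2S^{-2}$.

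On the packet (5.2), each of $\mathcal S$, $\mathcal R$, $x_1\partial_1$ and multiplication by $x_3$ costs a factor $O(\kappa L+L_3)=O(S^{3\vartheta})$. In three dimensions the support has diameter $O(L)$ and volume $O(L^2L_3)$. Hence
$$\|u_0\|_{m,a}\le S^{-(1-a)/2+C(m+1)\vartheta}.$$
In the planar case the support has area $O(LL_3)$. So the norms in Theorem 2(a) and (b) are at most $S^{-3/4+C(m+1)\vartheta}$ and $S^{-1/2+C(m+1)\vartheta}$, respectively.

Choose $\vartheta$ small, and then choose $S$ so that the relevant bound equals $\varepsilon$. ∎

**Sharpness for (EC).** The Strichartz estimates of [KLT] give, for divergence-free $f$ and $q>2$,
$$\|e^{-tPJ}f\|_{L^q_tW^{1,\infty}}\le C_q\|f\|_{H^3}.$$
Let $\|u_0\|_{H^4}\le\varepsilon$ and $b(T)=\int_0^T\|u\|_{W^{1,\infty}}dt$. Duhamel's formula and the $H^4$ energy estimate give $b\le C_qT^{1-1/q}\varepsilon(1+be^{Cb})$. A bootstrap yields $T_*\ge c_\delta\varepsilon^{-2+\delta}$ for every $\delta>0$.

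**Comparison with [JW].** For large $m$, the norm in Theorem 2(b) controls the norms used there. This is clear for the Sobolev norms and the $L^2$ norms of scaling derivatives.

For their $B$ and $X$ norms, let $f$ be one of their dispersive unknowns, with scaling fields applied, and let $\varphi$ be the polar angle of $\xi$. Then $|\sin^j\varphi\,\partial_\varphi^j\hat f|\lesssim\varepsilon\langle\xi\rangle^{-5}$ for $j\le2$. The set $\{|\xi|\sim2^k,\ |\sin\varphi|\sim2^p\}$ has measure $O(2^{2k+p})$. On it, the part of $\hat f$ with angular frequency $2^l\ge2^{-p}$ is $O(\varepsilon\langle\xi\rangle^{-5}2^{-2(l+p)})$. These bounds give $\|f\|_B+\|f\|_X\lesssim\varepsilon$.

### Theorem 3

**Seeds are robust.** Let $(X^-,X)$ be a seed produced by Proposition 4.1, with large parameters $(K,M)$. We work in its frame. By construction, $X-\mathrm{id}$ and $X^--\mathrm{id}$ have finite norm $\|\cdot\|_1$. Suppose flows $\tilde X_n^-,\tilde X_n$, possibly for another $\Omega$, satisfy the following as $n\to\infty$.

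1. Their residuals, relative to some initial data, tend to $0$ in $\|\cdot\|_{1/2}$.
2. Inequality (2.3) holds with $K^{3/2}$, and $\mathcal I(\tilde X_n^-)\le\mathcal I(X^-)+\frac12\log M$.
3. At $x=0$, the quantities $G$ (in $C^3$), $W$ and $|\mathbf a|$ of $\tilde X_n$ converge to those of $X$.

Then for large $n$, the exact solutions given by Lemma 2.3 form a seed with parameters $(K^2,M^2)$ and the same gain.

Indeed, the correction tends to $0$. The frame shrinks by a factor $K^{-C}\ge k^{-1/200}$, which is allowed because $\ell=k^{-1/200}$. The coefficients of (3.2) converge in $C^1$, so the wave and its fold persist with constant $K^2$. The width converges to $K^{-3N}$, which is interior to $[K^{-6N},K^{-2N}]$.

**The case $\Omega=1$.** It suffices to approximate a compactly supported Gevrey-2 field $v_0$. By Sections 4 and 5 there is a cascade $X_j$, on intervals contained in some $[0,T]$, whose data all have $H^m$ norm at most $\varepsilon$. If $T_*(v_0)\le T$ there is nothing to prove. Otherwise let $Y$ be the solution with data $v_0$ on $[0,T]$.

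As in Lemma 2.3, $\mathcal E$ is a polynomial map from $C^3_tH^3$ to $C^2_tH^3$ with invertible derivative at $Y$. So the solution depends analytically on its data. Composing with the Gevrey-2 map $b\mapsto v_0(\cdot+b)$ shows that $Y-\mathrm{id}$ and $\nabla Y$ have finite Gevrey norms at some radius.

Fix $j$ large. Add $(Y-\mathrm{id})(\cdot-ne_1)$ to both $X_{j-1}$ and $X_j$. By (2.2), each term of the residual contains a factor from the cascade that vanishes at infinity, and a translated factor. Dominated convergence gives condition 1. Conditions 2 and 3 hold because $Y$ is fixed while $K_j,M_j\to\infty$.

Apply Corollary 4.2 to the resulting seed. It changes the data by an amount tending to $0$ with $j$, since $\mathcal G_j/\log M_j\to\infty$. Translating back gives compactly supported blow-up data within $2\varepsilon$ of $v_0$.

**The case $\Omega=0$.** We first construct one seed. Write $J_1=e_3\times$, and let $(X^-,X)$ be a late seed of a cascade for $\Omega=1$ on $[0,T]$.

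The compactly supported field $v_n=\frac12\chi(x_3/n)\chi(|(x_1,x_2)|)J_1x$ has an explicit flow by rotations, with Gevrey bounds independent of $n$. Up to a gradient, $v_n\cdot\nabla v_n$ is a vertical field of size $O(1/n)$ on a set of volume $O(n)$. So the residual of this flow is $O(n^{-1/2})$.

Lemma 2.3 gives Euler solutions $Y_n$ on $[0,T]$. Their gradients obey Gevrey bounds depending only on $T$, and $\nabla Y_n\to e^{tJ_1/2}$ near the origin. Set
$$\tilde X_n=nY_n(t,x/n)+e^{tJ_1/2}(X-\mathrm{id}),$$
and define $\tilde X_n^-$ in the same way.

With $J=0$, $F=e^{tJ_1/2}$ and $\zeta=e^{tJ_1/2}\eta$, the right side of (2.2) equals $\mathcal E(\mathrm{id}+\eta)$ computed with $J=J_1$. Also $G,W,|\mathbf a|$ are unchanged by this passage to the inertial frame. So conditions 1–3 hold, and we obtain a seed for $\Omega=0$ with compactly supported data.

Its cascade $X_j$ has data bounded in $H^m$. For $\Omega=0$, $X_j(\lambda t)$ is again a solution, with data multiplied by $\lambda$. This rescaling changes $T$, $d$ and the constants in the definitions by fixed powers of $\lambda$. It preserves $\mathcal I$, $\mathcal G$ and $\mathcal L$.

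For fixed small $\lambda$ and large $j$, the robustness argument therefore applies to the rescaled seeds. We conclude as for $\Omega=1$. ∎

## References

[AB] L. Alpöge, T. Buckmaster, *Blowup for the Boussinesq equations with smooth forcing*, preprint (2026).

[ABC] L. Alpöge, T. Buckmaster, M. P. Coiculescu, *Finite-time singularity formation for the three-dimensional Euler equations*, arXiv:2611.26772.

[CC] A. D. D. Craik, W. O. Criminale, *Evolution of wavelike disturbances in shear flows: a class of exact solutions of the Navier–Stokes equations*, Proc. R. Soc. Lond. A 406 (1986).

[CHX] Chen, Hou, Xiang, *On finite-time blow-up of the 2D inviscid Boussinesq equations*, preprint (2026), as described in [SWZ].

[CM] D. Córdoba, L. Martínez-Zoroa, *Blow-up for the incompressible 3D-Euler equations with uniform $C^{1,\frac12-\epsilon}\cap L^2$ force*, arXiv:2309.08495.

[EW] T. M. Elgindi, K. Widmayer, *Sharp decay estimates for an anisotropic linear semigroup and applications to the SQG and inviscid Boussinesq systems*, arXiv:1410.1415.

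[G] E. Grenier, *On the nonlinear instability of Euler and Prandtl equations*, Comm. Pure Appl. Math. 53 (2000).

[GPW] Y. Guo, B. Pausader, K. Widmayer, *Global axisymmetric Euler flows with rotation*, Invent. Math. 231 (2023); arXiv:2109.01029.

[JK] C. Jurja, H. Ko, *The effect of linear stratification on the stability of a rest state in the 2D inviscid Boussinesq system*, arXiv:2508.04514.

[JW] C. Jurja, K. Widmayer, *Long-time stability of a stably stratified rest state in the inviscid 2D Boussinesq equation*, arXiv:2408.15154.

[KLT] Y. Koh, S. Lee, R. Takada, *Strichartz estimates for the Euler equations in the rotational framework*, J. Differential Equations 256 (2014).

[N] A. I. Neishtadt, *The separation of motions in systems with rapidly rotating phase*, J. Appl. Math. Mech. 48 (1984).

[O] OpenAI, *Finite time blowup for the Euler equation*, preprint (2026).

[RT] X. Ren, G. Tian, *Global solutions to the Euler–Coriolis system*, arXiv:2405.18390.

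[SWZ] F. Shao, D. Wei, Z. Zhang, *Finite-time blow-up for axisymmetric Euler equations with swirl*, arXiv:2612.10322.

[Z] F. Zheng, *Finite-time blowup of the Euler equation without forcing*, arXiv:2610.02509.
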